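\documentclass[11pt, letterpaper]{amsart}
\usepackage[margin=1.4in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\id}{id}
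\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\diag}{diag}

\title[Intersections of nuclear C*-algebras]{Decreasing intersections and fixed point algebras of nuclear C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a separable C*-algebra is exact if and only if it is the intersection of a decreasing sequence of nuclear C*-algebras. In the unital case, these can all be taken isomorphic to $\cO_2$. This answers, for all separable exact C*-algebras, Suzuki's question of how small an ambient nuclear C*-algebra can be. We also show that, for any non-compact second countable locally compact group, the fixed point algebras of its actions on $\cO_2$ are precisely the separable unital exact C*-algebras. Both results come from a construction inside an arbitrary separable unital prime $\cZ$-stable C*-algebra, which also yields a characterization of the AF-embeddable C*-algebras as the decreasing intersections of AF algebras.
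\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Injectivity of von Neumann algebras passes to decreasing intersections and to fixed point algebras of amenable groups. In both cases, the proof takes a weak* limit of completely positive maps. No such limit is available for C*-algebras, and the corresponding questions about nuclearity are of a different nature. There is one evident restriction, namely that a subalgebra of a nuclear C*-algebra is exact. Conversely, Kirchberg's embedding theorem \cite{KP} places every separable exact C*-algebra inside the Cuntz algebra $\cO_2$, but it does not say how closely the algebra can be approached from outside by nuclear ones.

In \cite{SuzukiIntersection}, Suzuki asked how small an ambient nuclear C*-algebra, or an ambient copy of $\cO_2$, can be taken for a given exact C*-algebra. He proved that it can be arbitrarily small for the reduced C*-algebra $C^*_\lambda(\Gamma)$ of a countable group with the approximation property (AP) of Haagerup and Kraus \cite{HK}, in the sense that $C^*_\lambda(\Gamma)$ is a decreasing intersection of copies of $\cO_2$. In particular, nuclearity does not pass to decreasing intersections. He also treated certain extensions of the reduced free group C*-algebras. For an arbitrary exact group, his intersection is only located between $C^*_\lambda(\Gamma)$ and the intersection of the group von Neumann algebra with the uniform Roe algebra. Thus the method does not identify it even for $\mathrm{SL}_3(\Z)$, which fails the AP \cite{LdlS}. In the later paper \cite{SuzukiFixed}, Suzuki realized algebras of the same kind as fixed point algebras of outer actions of infinite countable groups on $\cO_2$, and found fixed point algebras in Kirchberg algebras without the completely bounded approximation property.

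These constructions are built on amenable actions of the group $\Gamma$ and on their diagonal products, which have no counterpart for a general exact C*-algebra. To our knowledge, it has remained open which exact C*-algebras are decreasing intersections of nuclear ones, and which are fixed point algebras in nuclear ones. Our first result settles both problems in the separable setting: all of them are. We state it for unital algebras, and deal with the others in Section~\ref{sec:nonunital}.

\begin{thmintro}[Theorem~\ref{thm:exact}]\label{intro:A}
Let $B$ be a separable unital C*-algebra, and let $G$ be a non-compact second countable locally compact group. The following are equivalent:
\begin{enumerate}
\item $B$ is exact.
\item $B$ is isomorphic to the intersection of a decreasing sequence of nuclear C*-algebras.
\item $B \cong \bigcap_n \sigma^n(\cO_2)$ for some unital endomorphism $\sigma$ of $\cO_2$.
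\item $B$ is isomorphic to the fixed point algebra of a pointwise outer action of $G$ on $\cO_2$.
\item $B$ is isomorphic to the intersection of two unital copies of $\cO_2$ in $\cO_2$.
\end{enumerate}
\end{thmintro}

There are two other notions of a small ambient algebra, which should be distinguished from the present one. Ozawa \cite{Ozawa} asks for a nuclear C*-algebra between $B$ and its injective envelope, and Kalantar and Kennedy \cite{KK} provide one for the reduced C*-algebras of exact groups. Suzuki \cite{SuzukiMinimal} constructs non-nuclear subalgebras of nuclear C*-algebras which are contained in no proper nuclear subalgebra. The latter examples matter for us. They show that one cannot prove Theorem~\ref{intro:A} by fixing an arbitrary nuclear algebra around $B$ and shrinking it. We will instead move $B$ slightly each time that the ambient algebra is shrunk.

It turns out that this procedure does not use nuclearity. It needs some room in the ambient algebra, which is provided by absorption of the Jiang--Su algebra $\cZ$, and the only remaining obstruction is the presence of orthogonal ideals. Recall that a C*-algebra is \emph{prime} if any two non-zero ideals have non-zero product.

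\begin{thmintro}[Theorem~\ref{thm:prime}]\label{intro:B}
Let $D$ be a separable unital $\cZ$-stable C*-algebra, and let $G$ be a countably infinite group. The following are equivalent:
\begin{enumerate}
\item $D$ is prime.
\item For every unital C*-subalgebra $B \subseteq D$, there are an embedding $\phi \colon B \to D$, approximately unitarily equivalent to the inclusion, and an approximately inner endomorphism $\sigma$ of $D$, such that
\[ \bigcap_n \sigma^n(D) = D^\sigma = \phi(B). \]
\item For every unital C*-subalgebra $B \subseteq D$, there are such an embedding $\phi$, and a pointwise outer action $\alpha$ of $G$ on $D$ by approximately inner automorphisms, such that $D^\alpha = \phi(B)$.
\end{enumerate}
\end{thmintro}

With a stronger absorption hypothesis, the same is true for flows and for all other non-compact groups. Non-compactness cannot be dropped, since the fixed point algebra of a compact group is the range of a conditional expectation.

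\begin{thmintro}[Theorem~\ref{thm:actions}]\label{intro:C}
Let $D$ be a separable unital prime C*-algebra which absorbs $\cO_\infty$ or $M_{2^\infty}$, and let $G$ be a non-compact second countable locally compact group. Every unital C*-subalgebra of $D$ is isomorphic to the fixed point algebra of a pointwise outer action of $G$ on $D$.
\end{thmintro}

In particular, this applies to every unital Kirchberg algebra. Since $D$ is only required to be prime, we also obtain a stably finite analogue of Theorem~\ref{intro:A}.

\begin{corintro}[Corollary~\ref{cor:AF}]\label{intro:D}
A separable C*-algebra is AF-embeddable if and only if it is a decreasing intersection of AF algebras, and if and only if it is the fixed point algebra of an automorphism of an AF algebra.
\end{corintro}

Let us outline the argument. If $D$ absorbs a strongly self-absorbing algebra $\cE$, then $D \otimes 1 \subseteq D \otimes \cE \cong D$ is a proper copy of $D$ which almost contains any prescribed finite set. We need a copy which almost contains a prescribed finite subset of $B$, but stays away from a prescribed element $y \notin B$. In Section~\ref{sec:onestep}, we obtain it by conjugating with a unitary $\exp(i\pi a \otimes h)$, where $a \in D$ almost commutes with the finite set but not with $y$. The existence of $a$ is an approximate bicommutant theorem, of the kind proved by Voiculescu \cite{Voiculescu}, Arveson \cite{Arveson}, Hadwin \cite{Hadwin} and Farah \cite{Farah}, and this is where primeness enters. In Section~\ref{sec:tower}, we iterate this step, in the manner of an approximate intertwining.

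The element $h \in \cE$ is essentially arbitrary. If it is chosen almost invariant under an action on $\cE$, then the actions on the successive copies of $\cE$ combine into an action on $D$, much as in the approximation by conjugation method of Anosov and Katok \cite{AK}. Its fixed points are computed in Section~\ref{sec:fixed}. The use of tails and shifts of infinite products to isolate a subalgebra is already present in \cite{SuzukiIntersection, SuzukiFixed}.

\section{Preliminaries}

\subsection{Conventions and slice maps}

All tensor products are minimal. A unital subalgebra contains the unit of the ambient algebra, and all endomorphisms are unital *-homomorphisms. Two *-homomorphisms $\phi, \psi \colon B \to D$, with $B$ separable and $D$ unital, are \emph{approximately unitarily equivalent} if $\Ad u_n \circ \phi \to \psi$ pointwise in norm for some unitaries $u_n \in D$. An endomorphism is \emph{approximately inner} if it is approximately unitarily equivalent to the identity. Such endomorphisms are isometric, map each ideal into itself, and are closed under composition and pointwise limits.

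Actions are continuous in the point-norm topology. An action $\alpha$ is \emph{pointwise outer} if $\alpha_g$ is not inner for any non-trivial $g$. We write $D^\alpha$ for the fixed point algebra of an action or of an endomorphism.

For $\chi \in E^*$, the slice map $\id \otimes \chi \colon D \otimes E \to D$ has norm at most $\norm{\chi}$. We will use the following elementary facts.

\begin{lemma}\label{lem:slice}
Let $D$ and $E$ be unital C*-algebras, and let $z \in D \otimes E$. Each of the following conditions implies that $z \in D \otimes 1$.
\begin{enumerate}
\item For some faithful unital representation of $E$, the slice $(\id \otimes \chi)(z)$ is the same for all vector states $\chi$.
\item $E$ is simple, and $z$ commutes with $1 \otimes E$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case, let $y$ be the common value. By polarization, all slices of $z - y \otimes 1$ by vector functionals vanish, and so $z = y \otimes 1$. In the second case, fix a state $\omega$ on $E$. For $f \in D^*$, the element $(f \otimes \id)(z)$ is central in $E$, and is therefore the scalar $(f \otimes \omega)(z)$. Hence every $f \otimes \id$ annihilates $z - (\id \otimes \omega)(z) \otimes 1$, and this element is zero.
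\end{proof}

\subsection{Strongly self-absorbing C*-algebras}

A separable unital C*-algebra $\cE \neq \C$ is \emph{strongly self-absorbing} if there is an isomorphism $\cE \to \cE \otimes \cE$ which is approximately unitarily equivalent to $x \mapsto x \otimes 1$. A C*-algebra $D$ \emph{absorbs} $\cE$, or is \emph{$\cE$-stable}, if $D \cong D \otimes \cE$.

\begin{theorem}[{\cite[Sections~1 and~2]{TW}}]\label{thm:ssa}
The algebras $\cZ$, $\cO_\infty$ and $M_{2^\infty}$ are strongly self-absorbing. Every strongly self-absorbing $\cE$ has the following properties.
\begin{enumerate}
\item $\cE$ is simple, nuclear and infinite-dimensional, and $\cE \cong \cE^{\otimes \N}$.
\item Every endomorphism of $\cE$ is approximately inner.
\item If $D$ is separable, unital and $\cE$-stable, there is an isomorphism $D \to D \otimes \cE$ which is approximately unitarily equivalent to $x \mapsto x \otimes 1$.
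\end{enumerate}
\end{theorem}

Unital Kirchberg algebras, and in particular $\cO_2$, absorb $\cO_\infty$ \cite{KP}. Both $\cO_\infty$ and all infinite-dimensional UHF algebras absorb $\cZ$ \cite{JS}. From now on, $\cE$ always denotes a strongly self-absorbing C*-algebra.

\subsection{Representations of prime C*-algebras}

We need Voiculescu's theorem in the following form.

\begin{theorem}[{\cite{Voiculescu}; see also \cite[Section~II.5]{Davidson}}]\label{thm:voiculescu}
Let $H$ be a separable Hilbert space, and let $D \subseteq \cB(H)$ be a separable unital C*-subalgebra with $D \cap \cK(H) = 0$. For every unital representation $\kappa$ of $D$ on a separable Hilbert space $H_\kappa$, there are unitaries $W_n \colon H \oplus H_\kappa \to H$ such that
\[ \norm{W_n (x \oplus \kappa(x)) W_n^* - x} \to 0 \qquad (x \in D). \]
\end{theorem}

For the algebras that we consider, it can be applied in an irreducible representation.

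\begin{lemma}\label{lem:irreducible}
A separable unital prime $\cE$-stable C*-algebra $D$ has a faithful irreducible representation on a separable Hilbert space whose image contains no non-zero compact operator.
\end{lemma}

\begin{proof}
A separable prime C*-algebra has a faithful irreducible representation \cite[Proposition~4.3.6]{Pedersen}, necessarily on a separable space. Its tensor product with an irreducible representation of $\cE$ is a faithful irreducible representation of $D \otimes \cE \cong D$. If a non-zero $z \in D \otimes \cE$ were compact, then $(f \otimes \id)(z)$ would be a non-zero compact operator in $\cE$ for some vector functional $f$. This is impossible, since $\cE$ is simple, unital and infinite-dimensional.
\end{proof}

\section{Separating an element from a subalgebra}\label{sec:onestep}

Throughout this section and the next, $D$ is a separable unital prime $\cE$-stable C*-algebra, and $B \subseteq D$ is a unital C*-subalgebra. Our aim here is to carry out one step of the construction.

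The first lemma is a quantitative form of Farah's bicommutant theorem for ultrapowers of primitive C*-algebras \cite{Farah}. The estimate is important for us, so we include a proof. It combines the argument for Arveson's distance formula with the usual convexity argument for quasicentral approximate units, both of which can be found in \cite{Arveson}.

\begin{lemma}\label{lem:bicommutant}
Let $y \in D$, let $F \subseteq B$ be finite, and let $\varepsilon > 0$. There is a positive contraction $a \in D$ such that $\norm{[a,b]} < \varepsilon$ for all $b \in F$, and
\[ \norm{e^{i\pi a} y e^{-i\pi a} - y} > 2 \dist(y,B) - \varepsilon. \]
\end{lemma}

\begin{proof}
Let $d = \dist(y,B)$. If $d = 0$, take $a = 0$. Otherwise, the Hahn--Banach theorem gives a functional $f \in D^*$ of norm one with $f|_B = 0$ and $f(y) = d$. By polar decomposition, $f = \langle \kappa(\cdot)\xi, \eta \rangle$ for a unital representation $\kappa$ on a separable Hilbert space and unit vectors $\xi, \eta$. Let $P$ be the projection onto the closure of $\kappa(B)\xi$. Then $P$ commutes with $\kappa(B)$, and we have $P\xi = \xi$ and $P\eta = 0$. Consequently,
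\[ \big\langle \big( (1-2P)\kappa(y)(1-2P) - \kappa(y) \big)\xi, \eta \big\rangle = -2d. \]

Represent $D \subseteq \cB(H)$ as in Lemma~\ref{lem:irreducible}, and let $W_n$ be given by Theorem~\ref{thm:voiculescu}. For $n$ large enough, the projection $Q = W_n(0 \oplus P)W_n^*$ satisfies $\norm{[Q,b]} \leq \varepsilon/2$ for $b \in F$, and
\begin{equation}\label{eq:Q}
\norm{(1-2Q)y(1-2Q) - y} > 2d - \varepsilon.
\end{equation}

It remains to replace $Q$ by an element of $D$. Since the representation is irreducible, it identifies $\cB(H)$ with a central summand of $D^{**}$. Let $q$ be the projection in this summand corresponding to $Q$. Then $\norm{[q,b]} \leq \varepsilon/2$ in $D^{**}$ for $b \in F$. By Kaplansky's density theorem, there is a net of positive contractions $a_j \in D$ converging $\sigma$-strongly to $q$. There are likewise nets $c_{b,j} \in D$ of norm at most $\varepsilon/2$ converging weak* to $[q,b]$, and we may use the same index set for all of them. The net
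\[ \big( [a_j,b] - c_{b,j} \big)_{b \in F} \]
converges weakly to zero in $\bigoplus_{b \in F} D$. By Mazur's theorem, every tail of it has a convex combination of norm less than $\varepsilon/2$. The corresponding convex combinations of the $a_j$ form a net of positive contractions $a'_j \in D$ with $\norm{[a'_j,b]} < \varepsilon$ for $b \in F$, and $a'_j \to Q$ strongly on $H$.

It follows that $e^{\pm i\pi a'_j} \to 1-2Q$ strongly. By \eqref{eq:Q} and strong lower semicontinuity of the norm, some $a = a'_j$ has the required properties.
\end{proof}

We now use $a$ to change the position of a tensor factor of $D$. The following definition isolates the property of a family of endomorphisms of $\cE$ which allows us to keep control over it at the same time.

\begin{definition}
A set $\Sigma$ of endomorphisms of $\cE$ is \emph{slow} if, for every $\delta > 0$, there is a positive contraction $h \in \cE$ such that $0,1 \in \spec(h)$ and $\norm{\gamma(h) - h} \leq \delta$ for all $\gamma \in \Sigma$.
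\end{definition}

The set $\{\id\}$ is slow, and a reader interested only in decreasing intersections may take $\Sigma = \{\id\}$ until the end of Section~\ref{sec:tower}.

\begin{proposition}\label{prop:onestep}
Let $y \in D$, let $F \subseteq B$ and $S \subseteq D$ be finite, let $\Sigma$ be slow, and let $\varepsilon > 0$. There is an isomorphism $\Psi \colon D \to D \otimes \cE$, approximately unitarily equivalent to $x \mapsto x \otimes 1$, such that
\begin{enumerate}
\item $\norm{\Psi(b) - b \otimes 1} < \varepsilon$ for all $b \in F$;
\item $\dist(\Psi(y), D \otimes 1) > \dist(y,B) - \varepsilon$;
\item $\norm{(\id \otimes \gamma)(\Psi(s)) - \Psi(s)} < \varepsilon$ for all $s \in S$ and $\gamma \in \Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M \geq 1$ be a bound for the norms of the elements of $S$, and choose $\delta > 0$ with $(2 + 2\pi M)\delta < \varepsilon$. Apply Lemma~\ref{lem:bicommutant} to $y$, $F$ and $\delta$ to obtain $a \in D$, and let $h \in \cE$ witness that $\Sigma$ is slow with constant $\delta$. Composing the isomorphism of Theorem~\ref{thm:ssa}(3) with an inner automorphism, we obtain an isomorphism $\theta \colon D \to D \otimes \cE$, approximately unitarily equivalent to $x \mapsto x \otimes 1$, such that
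\[ \norm{\theta(x) - x \otimes 1} < \delta \qquad (x \in F \cup S \cup \{y\}). \]
Put $u = \exp(i\pi a \otimes h)$ and $\Psi = \Ad u \circ \theta$. We will use the standard estimates $\|[e^{iT},X]\| \leq \norm{[T,X]}$ and $\|e^{iT} - e^{iT'}\| \leq \norm{T - T'}$, valid for self-adjoint $T$ and $T'$.

For $b \in F$, the first of these gives $\norm{[u, b \otimes 1]} \leq \pi\delta$. Thus $\norm{\Psi(b) - b \otimes 1} < (1+\pi)\delta$, proving (1).

For (2), extend the evaluations of $C^*(1,h)$ at $0$ and $1$ to states $\omega_0$ and $\omega_1$ on $\cE$. The element $z = u(y \otimes 1)u^*$ lies in $D \otimes C^*(1,h)$, and
\[ (\id \otimes \omega_0)(z) = y, \qquad (\id \otimes \omega_1)(z) = e^{i\pi a} y e^{-i\pi a}. \]
The map $\id \otimes (\omega_1 - \omega_0)$ has norm at most $2$ and vanishes on $D \otimes 1$. Hence $\dist(z, D \otimes 1) > \dist(y,B) - \delta/2$. As $\norm{\Psi(y) - z} < \delta$, this proves (2).

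Finally, for $\gamma \in \Sigma$ we have $(\id \otimes \gamma)(u) = \exp(i\pi a \otimes \gamma(h))$, which is within $\pi\delta$ of $u$. Therefore $\id \otimes \gamma$ moves $u(s \otimes 1)u^*$ by at most $2\pi M\delta$ for $s \in S$, and so it moves $\Psi(s)$ by at most $(2 + 2\pi M)\delta$.
\end{proof}

\section{Decreasing sequences of tensor factors}\label{sec:tower}

We now split off copies of $\cE$ one after another. One point requires care. The copy of $B$ changes at each step, and we only control this change on finite sets. Thus, whenever we use the distance from an element to the current copy of $B$, we record an element which almost realizes it, and keep that element almost fixed from then on.

\begin{theorem}\label{thm:tower}
Let $\Sigma_1 \subseteq \Sigma_2 \subseteq \dots$ be slow sets of endomorphisms of $\cE$. There are isomorphisms $\Theta_k \colon D \to D \otimes \cE^{\otimes k}$, for $k \geq 0$, and an embedding $\phi \colon B \to D$, approximately unitarily equivalent to the inclusion, with the following properties.
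\begin{enumerate}
\item The algebras $N_k = \Theta_k^{-1}(D \otimes 1)$ decrease, and $\bigcap_k N_k = \phi(B)$.
\item For $\gamma \in \bigcup_m \Sigma_m$, the endomorphisms
\[ \gamma^{(k)} = \Theta_k^{-1} \circ (\id \otimes \gamma^{\otimes k}) \circ \Theta_k \]
converge pointwise to an approximately inner endomorphism $\widetilde\gamma$ of $D$, which fixes $\phi(B)$ pointwise. At each element of $D$, the convergence is uniform over $\gamma \in \Sigma_m$, for every $m$.
\item For every such $\gamma$ and every $k$, there is an endomorphism $\widetilde\gamma_k$ of $D$ with
\[ \Theta_k \circ \widetilde\gamma \circ \Theta_k^{-1} = \widetilde\gamma_k \otimes \gamma^{\otimes k}. \]
\end{enumerate}
\end{theorem}

\begin{proof}
We will choose isomorphisms $\Psi_k \colon D \to D \otimes \cE$ using Proposition~\ref{prop:onestep}, and set
\[ \Theta_0 = \id, \qquad \Theta_k = (\Psi_k \otimes \id_{\cE^{\otimes (k-1)}}) \circ \Theta_{k-1}. \]
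Write $\psi_k(x) = \Psi_k^{-1}(x \otimes 1)$ and $\rho_k(x) = \Theta_k^{-1}(x \otimes 1)$. Then $\rho_0 = \id$ and $\rho_k = \rho_{k-1} \circ \psi_k$. Each $\psi_k$ is approximately inner, hence so is each $\rho_k$, and the algebras $N_k = \rho_k(D)$ decrease.

\smallskip
\emph{The inductive choices.} Fix a sequence $(x_k)_{k \geq 1}$ in $D$ all of whose tails are dense, and a dense sequence $(c_k)_{k \geq 1}$ in $B$. Put $\varepsilon_k = 2^{-k}$. Suppose that $\Theta_{k-1}$ has been defined. Choose first $y_k \in D$, and then $b_k \in B$, such that
\begin{align}
\norm{x_k - \rho_{k-1}(y_k)} &\leq \dist(x_k, N_{k-1}) + \varepsilon_k, \label{eq:y} \\
\norm{y_k - b_k} &\leq \dist(y_k, B) + \varepsilon_k. \label{eq:b}
\end{align}
Let $F_k = \{b_1, \dots, b_k, c_1, \dots, c_k\}$. For some $n \geq 1$, we may approximate each of $\Theta_{k-1}(x_1), \dots, \Theta_{k-1}(x_k)$ within $\varepsilon_k/4$ by a sum of $n$ elementary tensors $s \otimes v$, with $s \in D$ and $\norm{v} \leq 1$. Let $S$ be the finite set of elements $s$ which occur. Let $\Psi_k$ be given by Proposition~\ref{prop:onestep}, applied to $y_k$, $F_k$, $S$, $\Sigma_k$ and the constant $\varepsilon_k/(2n)$. Its three conclusions give
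\begin{align}
&\norm{\rho_k(b) - \rho_{k-1}(b)} = \norm{b \otimes 1 - \Psi_k(b)} \leq \varepsilon_k \qquad (b \in F_k), \label{eq:cauchy} \\
&\dist(\rho_{k-1}(y_k), N_k) = \dist(\Psi_k(y_k), D \otimes 1) \geq \dist(y_k,B) - \varepsilon_k, \label{eq:far} \\
&\norm{(\id_D \otimes \gamma \otimes \id_{\cE^{\otimes (k-1)}})(\Theta_k(x_j)) - \Theta_k(x_j)} \leq \varepsilon_k, \label{eq:slow}
\end{align}
the last of these for all $j \leq k$ and $\gamma \in \Sigma_k$.

\smallskip
\emph{The intersection.} The sets $F_k$ increase and have dense union in $B$. By \eqref{eq:cauchy}, the limit $\phi(b) = \lim_k \rho_k(b)$ therefore exists for all $b \in B$. The map $\phi$ is an isometric unital *-homomorphism, and is approximately unitarily equivalent to the inclusion. Its range is contained in every $N_k$.

For the opposite inclusion, put $d_k = \dist(x_k, N_k)$. Since $N_k \subseteq N_{k-1}$, inequality \eqref{eq:y} gives $\norm{x_k - \rho_{k-1}(y_k)} \leq d_k + \varepsilon_k$. Using \eqref{eq:b} and \eqref{eq:far}, we deduce that
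\[ \norm{y_k - b_k} \leq \dist(\rho_{k-1}(y_k), N_k) + 2\varepsilon_k \leq 2d_k + 3\varepsilon_k. \]
Moreover, $b_k \in F_l$ for all $l \geq k$, so that $\norm{\phi(b_k) - \rho_{k-1}(b_k)} \leq 2\varepsilon_k$ by \eqref{eq:cauchy}. Adding these three estimates, we obtain
\[ \norm{x_k - \phi(b_k)} \leq 3 \dist(x_k, N_k) + 6\varepsilon_k. \]
Now let $x \in \bigcap_k N_k$. For every $k$, the last inequality shows that
\[ \dist(x, \phi(B)) \leq 4 \norm{x - x_k} + 6\varepsilon_k. \]
The right-hand side tends to zero along a subsequence. Hence $x \in \phi(B)$, and (1) holds.

\smallskip
\emph{The endomorphisms.} By the definition of $\Theta_k$,
\[ \gamma^{(k-1)} = \Theta_k^{-1} \circ (\id_D \otimes \id_\cE \otimes \gamma^{\otimes (k-1)}) \circ \Theta_k. \]
Applying the contraction $\Theta_k^{-1} \circ (\id_D \otimes \id_\cE \otimes \gamma^{\otimes (k-1)})$ to the difference in \eqref{eq:slow}, we get
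\[ \|\gamma^{(k)}(x_j) - \gamma^{(k-1)}(x_j)\| \leq \varepsilon_k \qquad (j \leq k,\ \gamma \in \Sigma_k). \]
This proves the convergence asserted in (2) at each $x_j$, and hence, by density, at each element of $D$. Every $\gamma^{(k)}$ is approximately inner by Theorem~\ref{thm:ssa}(2), and fixes $N_k \supseteq \phi(B)$ pointwise. The limit $\widetilde\gamma$ is thus approximately inner and fixes $\phi(B)$.

Finally, for $l \geq k$ we have $\Theta_l = (\Theta_{l,k} \otimes \id_{\cE^{\otimes k}}) \circ \Theta_k$ for an isomorphism $\Theta_{l,k} \colon D \to D \otimes \cE^{\otimes (l-k)}$. Consequently,
\[ \Theta_k \circ \gamma^{(l)} \circ \Theta_k^{-1} = \big( \Theta_{l,k}^{-1} \circ (\id \otimes \gamma^{\otimes (l-k)}) \circ \Theta_{l,k} \big) \otimes \gamma^{\otimes k}. \]
Evaluating on $D \otimes 1$ shows that the first tensor factor converges pointwise as $l \to \infty$. Its limit is the endomorphism $\widetilde\gamma_k$ required in (3).
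\end{proof}

\section{Fixed point algebras and tail algebras}\label{sec:fixed}

Theorem~\ref{thm:tower} transports suitable actions from $\cE$ to $D$, in such a way that $\phi(B)$ is fixed. In this section, we choose actions for which nothing else is fixed. Here $G$ is a non-compact second countable locally compact group, and $g \to \infty$ means that $g$ leaves every compact set.

Slowness is easy to arrange, and does not require any amenability of $G$. The following is the standard construction of an almost invariant approximate unit; compare \cite[Lemma~1.4]{Kasparov}.

\begin{lemma}\label{lem:slow}
Let $\beta$ be an action of $G$ on $\cE$ with a non-faithful invariant state $\omega$. Then $\{\beta_g : g \in K\}$ is slow for every compact set $K \subseteq G$.
\end{lemma}

\begin{proof}
The set $L = \{v \in \cE : \omega(v^*v) = \omega(vv^*) = 0\}$ is a non-zero invariant C*-subalgebra. Let $(v_n)$ be an increasing approximate unit for $L$, with $\norm{v_1} \geq 1/2$. For each $g$, both $(v_n)$ and $(\beta_g(v_n))$ converge weak* to the unit of $L^{**}$. Let $X$ be the unit ball of $\cE^*$ with the weak* topology. The continuous functions
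\[ (g,\chi) \mapsto \chi(\beta_g(v_n) - v_n) \]
on $K \times X$ are uniformly bounded and tend to zero pointwise. By dominated convergence, they tend to zero weakly in $C(K \times X)$. Given $\delta > 0$, Mazur's theorem yields a convex combination $v$ of the $v_n$ with $\norm{\beta_g(v) - v} \leq \delta/2$ for $g \in K$. Since $v \geq v_1$, the element $h = v/\norm{v}$ is moved by at most $\delta$. It is positive of norm one and $\omega(h) = 0$, so $0,1 \in \spec(h)$.
\end{proof}

We call an action $\beta$ on a simple unital C*-algebra $E$ \emph{mixing} if there are a state $\omega$ on $E$ and a unital representation of $E$ in which
\[ \beta_g(v) \to \omega(v)1 \qquad (g \to \infty) \]
in the weak operator topology, for all $v \in E$. This property passes to finite and countable tensor powers: use the tensor product representation (along any fixed unit vector, in the infinite case), and check convergence on elementary tensors.

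\begin{proposition}\label{prop:models}
Assume either that $G$ is discrete, or that $\cE$ is $\cO_\infty$ or $M_{2^\infty}$. Then there is a mixing action $\beta$ of $G$ on $\cE$ such that
\begin{enumerate}
\item $\{\beta_g : g \in K\}$ is slow for every compact set $K \subseteq G$;
\item for every non-trivial $g \in G$, there is a bounded central sequence $(v_n)$ in $\cE$ with $\inf_n \norm{\beta_g(v_n) - v_n} > 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to find a faithful mixing action with a non-faithful invariant state. Indeed, its infinite tensor power, which acts on $\cE^{\otimes \N} \cong \cE$, is again mixing and has a non-faithful invariant state. It satisfies (1) by Lemma~\ref{lem:slow}. It satisfies (2), since we can place an element moved by $g$ in the $n$-th tensor factor.

If $G$ is discrete, take the Bernoulli shift on $\cE^{\otimes G} \cong \cE$. Let $\omega$ be the product of copies of one non-faithful state on $\cE$. If $v$, $w$ and $w'$ involve only finitely many tensor factors, then
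\[ \omega(w' \beta_g(v) w) = \omega(v)\omega(w'w) \]
for all but finitely many $g$. The action is therefore mixing in the GNS representation of $\omega$.

For general $G$, let $\ell(\xi)$, for $\xi \in L^2(G)$, be the creation operators on either the full or the antisymmetric Fock space over $L^2(G)$. As $L^2(G)$ is separable and infinite-dimensional, they generate $\cO_\infty$ in the first case \cite{Evans}, and the CAR algebra $M_{2^\infty}$ in the second. The left regular representation $\lambda$ induces a faithful continuous action with $\beta_g(\ell(\xi)) = \ell(\lambda_g \xi)$. The vacuum state $\omega$ is invariant, and is not faithful since it annihilates $\ell(\xi)\ell(\xi)^*$. In both cases, the algebra is densely spanned by $1$ and the monomials
\[ v = \ell(\xi_1) \cdots \ell(\xi_p) \ell(\eta_1)^* \cdots \ell(\eta_q)^*, \qquad p + q \geq 1, \]
and $\omega$ vanishes on these monomials. We have $\lambda_g \eta \to 0$ weakly as $g \to \infty$. Testing on finite-particle product vectors, we see that $\ell(\lambda_g \eta)^* \to 0$ strongly. Hence either $\beta_g(v)$ or its adjoint tends to zero strongly, and the action is mixing.
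\end{proof}

\begin{theorem}\label{thm:actions}
Let $D$ be a separable unital prime C*-algebra, let $B \subseteq D$ be a unital C*-subalgebra, and let $G$ be a non-compact second countable locally compact group. Assume one of the following:
\begin{itemize}
\item $G$ is discrete and $D$ absorbs $\cZ$.
\item $D$ absorbs $\cO_\infty$ or $M_{2^\infty}$.
\end{itemize}
Then there are an embedding $\phi \colon B \to D$, approximately unitarily equivalent to the inclusion, and a pointwise outer action $\alpha$ of $G$ on $D$ by approximately inner automorphisms, such that $D^\alpha = \phi(B)$. In fact, $\phi(B)$ is the fixed point algebra of every non-compact closed subgroup of $G$.
\end{theorem}

\begin{proof}
Let $\cE$ be the algebra absorbed by $D$, and let $\beta$ be given by Proposition~\ref{prop:models}. Choose increasing compact sets $K_m$ whose interiors cover $G$. Apply Theorem~\ref{thm:tower} with $\Sigma_m = \{\beta_g : g \in K_m\}$, and put $\alpha_g = \widetilde{\beta_g}$. For each $k$, the map $g \mapsto \beta_g^{(k)}$ is an action on $D$. These actions converge to $\alpha$ at each element of $D$, uniformly on compact subsets of $G$. Hence $\alpha$ is a continuous action. It consists of approximately inner automorphisms, and it fixes $\phi(B)$.

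Suppose that $x \in D$ is fixed by a non-compact closed subgroup, and choose a sequence $g_n \to \infty$ in that subgroup. Fix $k \geq 1$ and let $z = \Theta_k(x)$. By Theorem~\ref{thm:tower}(3), there are endomorphisms $\mu_n$ of $D$ with $z = (\mu_n \otimes \beta_{g_n}^{\otimes k})(z)$. Represent $\cE^{\otimes k}$ so as to witness that $\beta^{\otimes k}$ is mixing; this representation is faithful by simplicity. For any two vector states $\chi$ and $\chi'$, the functionals
\[ f_n = (\chi - \chi') \circ \beta_{g_n}^{\otimes k} \]
are uniformly bounded and tend to zero weak*. Approximating $z$ by sums of elementary tensors, we find that $(\id \otimes f_n)(z) \to 0$ in norm. Therefore
\[ (\id \otimes (\chi - \chi'))(z) = \mu_n\big( (\id \otimes f_n)(z) \big) \to 0. \]
The left-hand side does not depend on $n$, so it vanishes. Lemma~\ref{lem:slice}(1) gives $z \in D \otimes 1$, that is, $x \in N_k$. As $k$ was arbitrary, $x \in \phi(B)$.

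It remains to check outerness. Let $g$ be non-trivial, and let $(v_n)$ be as in Proposition~\ref{prop:models}(2). The elements $w_n = \Theta_1^{-1}(1 \otimes v_n)$ form a central sequence in $D$, and Theorem~\ref{thm:tower}(3) gives
\[ \norm{\alpha_g(w_n) - w_n} = \norm{\beta_g(v_n) - v_n}. \]
This is bounded away from zero, whereas it would tend to zero if $\alpha_g$ were inner.
\end{proof}

Replacing the Bernoulli shift by a one-sided shift makes the whole decreasing sequence come from a single endomorphism.

\begin{proposition}\label{prop:tail}
Let $D$ be a separable unital prime $\cZ$-stable C*-algebra, and let $B \subseteq D$ be a unital C*-subalgebra. There are an embedding $\phi \colon B \to D$, approximately unitarily equivalent to the inclusion, and an approximately inner endomorphism $\sigma$ of $D$, such that $\bigcap_n \sigma^n(D) = D^\sigma = \phi(B)$.
\end{proposition}

\begin{proof}
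Let $\gamma(v) = 1 \otimes v$ be the shift on $\cE = \cZ^{\otimes \N} \cong \cZ$. Choose a positive contraction $c$ in the first tensor factor with $0,1 \in \spec(c)$, and put
\[ h = \frac{1}{m} \sum_{j=0}^{m-1} \gamma^j(c). \]
The joint spectrum of $c, \gamma(c), \dots, \gamma^{m-1}(c)$ is $\spec(c)^m$, and so $0,1 \in \spec(h)$. Since $\norm{\gamma(h) - h} \leq 1/m$, the set $\{\gamma\}$ is slow. Apply Theorem~\ref{thm:tower} with all $\Sigma_m$ equal to $\{\gamma\}$, and let $\sigma = \widetilde\gamma$. Then
\[ \phi(B) \subseteq D^\sigma \subseteq \bigcap_n \sigma^n(D). \]

Let $x$ belong to the last algebra, and fix $k \geq 1$. By Theorem~\ref{thm:tower}(3), we have $\Theta_k(x) \in D \otimes \gamma^n(\cE)^{\otimes k}$ for all $n$. Thus $\Theta_k(x)$ commutes with the first $n$ tensor factors of each copy of $\cE$, for all $n$, and hence with $1 \otimes \cE^{\otimes k}$. Lemma~\ref{lem:slice}(2) gives $x \in N_k$, and we conclude that $x \in \phi(B)$.
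\end{proof}

The next result shows that primeness is needed in both of the preceding statements.

\begin{proposition}\label{prop:converse}
Let $D$ be a unital C*-algebra which is not prime. There is a separable unital commutative C*-subalgebra $B \subseteq D$ with the following property. If $\phi \colon B \to D$ is approximately unitarily equivalent to the inclusion, then $\phi(B)$ is not the set of common fixed points of any family of approximately inner endomorphisms.
\end{proposition}

\begin{proof}
Let $I_1$ and $I_2$ be non-zero orthogonal ideals, and choose positive elements $b_j \in I_j$ of norm one. Put $B = C^*(1, b_1 + b_2)$, and suppose that $\phi = \lim_n \Ad u_n|_B$. The norm on $I_1 \oplus I_2$ is the maximum of the norms of the components. Hence both limits $c_j = \lim_n u_n b_j u_n^* \in I_j$ exist, and $\phi(B) = C^*(1, c_1 + c_2)$.

An approximately inner endomorphism maps each $I_j$ into itself. If it fixes $c_1 + c_2$, it therefore fixes $c_1$. On the other hand, $c_1$ and $c_2$ are orthogonal positive elements of norm one, so $C^*(1,c_1,c_2)$ has characters sending $(c_1,c_2)$ to $(1,0)$ and to $(0,1)$. These agree on $\phi(B)$ and differ on $c_1$. Thus $c_1 \notin \phi(B)$.
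\end{proof}

Combining the last three results gives Theorem~\ref{intro:B}.

\begin{theorem}\label{thm:prime}
For a separable unital $\cZ$-stable C*-algebra $D$ and a countably infinite group $G$, the three conditions of Theorem~\ref{intro:B} are equivalent.
\end{theorem}

\begin{proof}
Primeness implies condition (2) by Proposition~\ref{prop:tail}, and condition (3) by Theorem~\ref{thm:actions}. Each of these implies primeness by Proposition~\ref{prop:converse}.
\end{proof}

We can now return to exact C*-algebras.

\begin{theorem}\label{thm:exact}
For a separable unital C*-algebra $B$ and a non-compact second countable locally compact group $G$, the five conditions of Theorem~\ref{intro:A} are equivalent.
\end{theorem}

\begin{proof}
Each of conditions (2)--(5) places $B$ inside a nuclear C*-algebra, and so implies exactness. Conversely, if $B$ is exact, then it embeds unitally into $\cO_2$ \cite[Theorem~2.8]{KP}. The algebra $\cO_2$ is simple, and absorbs both $\cO_\infty$ and $\cZ$. Proposition~\ref{prop:tail} gives (3), which implies (2), and Theorem~\ref{thm:actions} gives (4).

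For (5), use (4) with the group $\Z$ to find an automorphism $\alpha$ of $\cO_2$ whose fixed point algebra is isomorphic to $B$. The algebras
\[ \{\diag(x,x) : x \in \cO_2\} \quad \text{and} \quad \{\diag(x,\alpha(x)) : x \in \cO_2\} \]
are unital copies of $\cO_2$ in $M_2(\cO_2) \cong \cO_2$, and their intersection is isomorphic to $B$.
\end{proof}

\section{Algebras without a unit}\label{sec:nonunital}

For a non-unital C*-algebra $B$, we apply the previous results to the unitization $B^+$, and then pass to hereditary subalgebras.

\begin{lemma}\label{lem:nonunital}
Let $B$ be separable and non-unital, let $b \in B$ be a strictly positive contraction, and let $B^+ \subseteq D$ be a unital inclusion.
\begin{enumerate}
\item If $B^+ = \bigcap_k N_k$ for C*-subalgebras $N_k \subseteq D$, then $B = \bigcap_k \overline{bN_kb}$.
\item If $B^+ = D^\alpha$ for an action $\alpha$, then $\overline{bDb}$ is invariant, and its fixed point algebra is $B$.
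\end{enumerate}
None of these hereditary subalgebras is unital.
\end{lemma}

\begin{proof}
We have $B = \overline{bBb}$. If $x \in B^+ \cap \overline{bDb}$, then $x = \lim_n b^{1/n}x \in B$. Hence $B^+ \cap \overline{bDb} = B$, which proves (1) and (2). If one of the hereditary subalgebras were unital, its strictly positive element $b$ would be invertible in it. The sequence $b^{1/n}$ would then converge in norm to a unit for $B$.
\end{proof}

\begin{corollary}\label{cor:nonunital}
Every separable non-unital exact C*-algebra is isomorphic to a decreasing intersection of copies of $\cO_2 \otimes \cK$. For every non-compact second countable locally compact group $G$, it is also isomorphic to the fixed point algebra of an action of $G$ on $\cO_2 \otimes \cK$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:exact} to the unitization, and then use Lemma~\ref{lem:nonunital}. A non-zero non-unital hereditary subalgebra of $\cO_2$ is stable by Zhang's dichotomy \cite[Proposition~4.1.3]{Rordam}, and is therefore isomorphic to $\cO_2 \otimes \cK$ by Brown's stable isomorphism theorem \cite{Brown}.
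\end{proof}

\section{Applications and examples}

\subsection{Reduced group C*-algebras}

A discrete group is exact when its reduced C*-algebra is. Theorem~\ref{intro:A} thus removes the approximation property from the theorem of \cite{SuzukiIntersection}, and leaves a condition which is also necessary.

\begin{corollary}
A countable group $\Gamma$ is exact if and only if $C^*_\lambda(\Gamma)$ is isomorphic to a decreasing intersection of copies of $\cO_2$.
\end{corollary}

\begin{example}
The algebra $C^*_\lambda(\mathrm{SL}_3(\Z))$ is exact, but does not have the operator space approximation property \cite{LdlS}. It is nevertheless a decreasing intersection of copies of $\cO_2$, the intersection of just two such copies, and the fixed point algebra of a flow on $\cO_2$.
\end{example}

\subsection{Subalgebras of AF algebras}

An AF-embeddable algebra need not embed into a simple unital AF algebra, as it need not have a faithful trace. It does always embed into a prime one, which is enough for our purposes.

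\begin{corollary}\label{cor:AF}
Let $B$ be a separable C*-algebra, and let $G$ be a non-compact second countable locally compact group. The following are equivalent:
\begin{enumerate}
\item $B$ embeds into an AF algebra.
\item $B$ is isomorphic to a decreasing intersection of AF algebras.
\item $B$ is isomorphic to the fixed point algebra of an action of $G$ on an AF algebra.
\end{enumerate}
\end{corollary}

\begin{proof}
Only the implications from (1) need proof, and we may assume that $B \neq 0$. We use that AF algebras are closed under passing to hereditary subalgebras \cite{Elliott} and under extensions \cite[Theorem~III.6.3]{Davidson}. By Lemma~\ref{lem:nonunital}, we may assume that $B$ is unital. After passing to a corner, $B$ is then a unital subalgebra of an AF algebra $A$.

Represent $A$ faithfully and unitally on a separable Hilbert space $H$. The algebra $A + \cK(H)$ is AF and acts irreducibly. Hence
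\[ D = (A + \cK(H)) \otimes M_{2^\infty} \]
is a unital prime AF algebra which contains $B$ unitally, and which absorbs $M_{2^\infty}$ and $\cZ$. Now apply Proposition~\ref{prop:tail} and Theorem~\ref{thm:actions}.
\end{proof}

\begin{example}
Let $X$ be a non-empty compact metrizable space. Since $X$ is a continuous image of the Cantor set, $C(X)$ embeds unitally into $M_{2^\infty}$. It is therefore isomorphic to $\bigcap_n \sigma^n(M_{2^\infty})$ for some endomorphism $\sigma$, and to the fixed point algebra of a flow on $M_{2^\infty}$. Similarly, Schafhauser \cite{Schafhauser} proved that $C^*_\lambda(\Gamma)$ embeds unitally into the universal UHF algebra for every countable amenable group $\Gamma$. All of these group C*-algebras are thus decreasing intersections of copies of the universal UHF algebra.
\end{example}

\end{document}
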